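# Global regularity of the interface in the time-fractional Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-phase Stefan problem with a Riemann–Liouville memory flux of order $\alpha\in(0,1)$, in any dimension, with bounded initial enthalpy and nondecreasing boundary temperature. We prove that the unique global solution has a sharp interface in the initially frozen region, and that the melting time is locally Lipschitz. Outside a closed rectifiable singular set, the interface is $C^\infty$ in space and time and satisfies the Stefan condition pointwise. In dimensions $n\le3$ there are no singular points at almost every time. On the half-line with constant boundary temperature, the front is smooth for all positive times and satisfies $s(t)=ct^{\alpha/2}+O(1)$.

## 1. Introduction

Anomalous melting is modelled by making the heat flux nonlocal either in space or in time. Ryszewska [R] solved the one-dimensional space-fractional problem globally, and noted that only partial results were available in the time-fractional case. The space-fractional Caputo flux is intrinsically one-dimensional (see the survey [RRV]). The memory flux makes sense in every dimension, and is the subject of this paper.

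Fix $\alpha\in(0,1)$ and write $I^\alpha f(t)=\Gamma(\alpha)^{-1}\int_0^t(t-t')^{\alpha-1}f(t')\,dt'$. The model of Voller, Falcini and Garra [VFG] is
$$\partial_t(u+\chi)+\operatorname{div}\mathbf q=0,\qquad \mathbf q=-\partial_tI^\alpha\nabla u. \tag{1.1}$$
Here $u\ge0$ is the temperature, and the liquid fraction $\chi\in[0,1]$ equals $1$ where $u>0$.

### Previous results

The one-dimensional free boundary formulation of (1.1) was derived in [RBT, KR1], assuming a sharp, advancing and sufficiently regular interface. The linear equation with a prescribed boundary was treated in [KRR]. Kubica and Ryszewska [KR2] constructed a self-similar solution with front $ct^{\alpha/2}$. Krasnoshchok [K] obtained classical solutions of the one-dimensional Riemann–Liouville problem **locally in time**. Weak and viscosity solutions of time-fractional obstacle problems are studied in [LS, dTQR], where the regularity results concern the solution and not its free boundary.

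To my knowledge, regularity of the interface for general data was not known globally in time, even for $n=1$, and no regularity theory for it existed for $n\ge2$.

For the classical problem ($\alpha=1$), smoothness outside a singular set is due to Caffarelli [C1] and Kinderlehrer–Nirenberg [KN]. Figalli, Ros-Oton and Serra [FRS2] proved smoothness at almost every time in $\mathbb R^3$. We prove both statements for every $\alpha\in(0,1)$.

### Results

Let $\Omega\subset\mathbb R^n$ be a bounded smooth domain. The data are:

- an initial enthalpy $0\le e_0\in L^\infty(\Omega)$;
- a boundary temperature $g\in C^2(\overline\Omega\times[0,\infty))$ that is nonnegative and nondecreasing in $t$ on $\partial\Omega$.

A *weak solution* is a pair $(u,\chi)$ with $u\ge0$, $0\le\chi\le1$, and $\chi=1$ a.e. on $\{u>0\}$, such that for every $T$
$$u\in L^2(\Omega\times(0,T)),\qquad w:=I^\alpha u\in I^\alpha g+L^2(0,T;H^1_0(\Omega)),\qquad u+\chi-e_0=\Delta w. \tag{1.2}$$
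This is (1.1) integrated in time, and $\mathbf q=-\nabla w_t$.

Let $O$ be the initial ice, that is, the largest open subset of $\Omega$ on which $e_0=0$ a.e. For a block of ice in a heated container, $O=\Omega$. We assume no regularity of $\partial O$ and study the interface inside $O$.

**Theorem 1.** Let $n\ge1$ and $\alpha\in(0,1)$. There is a unique weak solution, and it has the following properties.

**(a) Sharp interface.** In $O\times(0,\infty)$ we have $u\in C^{1-\alpha}_{\rm loc}$, $\chi=1_{\{u>0\}}$, and $\{u>0\}=\{t>\tau(x)\}$. The melting time $\tau:O\to(0,\infty]$ is locally Lipschitz on the open set $O_*=\{\tau<\infty\}$, and
$$\Gamma_t:=O\cap\partial\{u(\cdot,t)>0\}=\{\tau=t\}.$$

**(b) Smoothness.** There is a relatively closed set $\Sigma\subset O_*$, covered by countably many Lipschitz hypersurfaces, such that $\tau$ is $C^\infty$ and $\nabla\tau\ne0$ on $O_*\setminus\Sigma$. For $x\in O_*\setminus\Sigma$, the functions $u,w$ are $C^\infty$ near $(x,t)$ whenever $t>\tau(x)$. Moreover, the Stefan condition holds at $x$: with $\nu=-\nabla\tau(x)/|\nabla\tau(x)|$,
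$$\frac1{|\nabla\tau(x)|}=-\lim_{a\downarrow0}\mathbf q(x+a\nu,\tau(x))\cdot\nu .$$

**(c) Singular times are rare.** If $n\le3$, then $\Gamma_t\cap\Sigma=\emptyset$ for almost every $t$, so $\Gamma_t$ is a $C^\infty$ hypersurface for almost every $t$. If $n=2$, the exceptional times have Hausdorff dimension at most $1/2$. If $n\ge4$, then $\mathcal H^{n-3}(\Gamma_t\cap\Sigma)=0$ for almost every $t$.

Exceptional times cannot be excluded. Where a piece of ice disappears, $\tau$ has a local maximum, and such a point lies in $\Sigma$.

**Corollary 2.** Let $\Omega=(0,\infty)$, let $g>0$ be constant, and let $e_0=(1+u_0)1_{(0,b)}$ with $b\ge0$ and $0\le u_0\in L^\infty$. There is a unique weak solution with bounded support on bounded time intervals. Its front $s$ is $C^\infty$ on $(0,\infty)$, with $s'>0$, and
$$s(t)=c\,t^{\alpha/2}+O(1)\qquad(t\to\infty),$$
where $c>0$ depends only on $\alpha$ and $g$.

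### Method

The function $w$ is a fractional version of Duvaut's transform [D]. Its construction is standard, and each of its time slices solves an elliptic obstacle problem. The right-hand side of that problem is only Hölder continuous and depends on the history, so elliptic theory alone gives neither (b) nor (c). We use three further ingredients.

1. The memory makes $w_t$ dominate, up to a constant, both $|\nabla w|$ and all of its own past values (§3). The last step of the proof is a barrier argument of Caffarelli [C2].
2. Smoothness follows from a boundary integral equation, by comparing the interface with its mollification (§4).
3. At the most degenerate singular points there is a dichotomy (§5). Either the memory term is small enough for a cubic estimate, or $w_t$ is so large that the nearby ice melts even faster than that estimate would imply.

Bounding the time in which ice near a singular point disappears is the strategy of [M1, FRS1, FRS2]. Our cubic estimate uses an explicit test function. It was inspired by the integration by parts with which Franceschini and Savin [FS] exclude frequencies in $(2,3)$ for the thin obstacle problem.

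## 2. Weak solutions

### 2.1. The operator

Extend $u,\chi,w$ by zero to $t\le0$. Put
$$\partial^\alpha v(t)=c_\alpha\int_0^\infty\frac{v(t)-v(t-h)}{h^{1+\alpha}}\,dh,\qquad c_\alpha=\frac{\alpha}{\Gamma(1-\alpha)},\qquad L=\partial^\alpha-\Delta .$$
For bounded $v$ on $D\times(-\infty,T)$, the distribution $Lv$ is defined by duality. If $v$ is absolutely continuous in $t$ and independent of $t$ for very negative $t$, then
$$\partial^\alpha v(t)=\frac1{\Gamma(1-\alpha)}\int_{-\infty}^t(t-t')^{-\alpha}v_t(t')\,dt'. \tag{2.1}$$

**Lemma 2.1 (maximum principle).** Let $D$ be bounded and open, and let $v$ be bounded and continuous on $\overline D\times(-\infty,T]$. Suppose that $v\le0$ on $\partial D\times(-\infty,T]$ and for all sufficiently negative $t$. If $Lv\le0$ in $\{v>0\}$, then $v\le0$.

*Proof.* Suppose $\sup v>0$. Convolve $v$ with a nonnegative mollifier supported in $B_\varepsilon\times(0,\varepsilon)$. For small $\varepsilon$, the result $v_\varepsilon$ has a positive maximum at a point with $x$ in the interior, and $v>0$ within distance $2\varepsilon$ of that point. Hence $Lv_\varepsilon\le0$ there. But at this maximum $-\Delta v_\varepsilon\ge0$ and $\partial^\alpha v_\varepsilon>0$. ∎

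Let $\Phi^d_s$ be the heat kernel of $\mathbb R^d$. Let $\omega_s$ be the one-sided stable probability density, defined by $\int_0^\infty e^{-\lambda t}\omega_s(t)\,dt=e^{-s\lambda^\alpha}$. We use the following standard facts [Z]: $\omega_s(t)=s^{-1/\alpha}\omega_1(s^{-1/\alpha}t)$; the function $\omega_1\in C^\infty(\mathbb R)$ vanishes for $t\le0$; and $|\omega_1^{(j)}(t)|\le C_j(1+|t|)^{-1-\alpha-j}$. The kernel
$$K(x,t)=\int_0^\infty\Phi^n_s(x)\,\omega_s(t)\,ds\ \ge0$$
has Fourier–Laplace transform $(\lambda^\alpha+|\xi|^2)^{-1}$ and is integrable on $\mathbb R^n\times(0,T)$. Thus convolution with $K$ inverts $L$ on functions that have compact support in $x$ and vanish for very negative $t$. Differentiation under the integral gives $N=N(n,\alpha)\ge1$ such that all space-time derivatives of order $j$ satisfy
$$|\partial^jK(x,t)|\le C_j|x|^{-N(j+1)}\qquad(0<|x|\le1,\ t\in\mathbb R). \tag{2.2}$$

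### 2.2. Existence and uniqueness

Fix $T$. Let $\Lambda(t)=Mt_+^\alpha/\Gamma(1+\alpha)$, where $M$ is chosen so that $e_0\le M$ and $0\le\partial_tI^\alpha g\le\Lambda'$ on $\partial\Omega\times(0,T]$. Note that $L\Lambda=M1_{\{t>0\}}$.

**Proposition 2.2.** There is a unique weak solution. The functions $w,\nabla w$ are bounded and continuous in $\Omega\times(-\infty,T]$, and
$$Lw=e_01_{\{t>0\}}-\chi,\qquad 0\le w_t\le\Lambda',\qquad \{u>0\}=\{w>0\}.$$

*Proof. Uniqueness.* Let $(U,X)$ be the difference of two solutions, so that $UX\ge0$. In a basis of Dirichlet eigenfunctions, $U_k+X_k=-\lambda_kI^\alpha U_k$. Multiply by $U_k$, integrate in time and sum over $k$. Since $\int_0^Tf\,I^\alpha f\,dt\ge0$ for $f\in L^2(0,T)$, we get $\iint(U^2+UX)\le0$. So $U=0$, and then $X=0$.

*Existence.* Let $e^{s\Delta}$ be the Dirichlet heat semigroup of $\Omega$. It satisfies
$$\|e^{s\Delta}f\|_\infty+\sqrt s\,\|\nabla e^{s\Delta}f\|_\infty\le Ce^{-cs}\|f\|_\infty .$$
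For bounded $f$ vanishing when $t\le0$, the function
$$\mathcal Rf(t)=\int_0^\infty\!\!\int_0^\infty\omega_s(h)\,e^{s\Delta}f(t-h)\,dh\,ds$$
solves $L\mathcal Rf=f$ with zero data. On bounded sets of $f$, the functions $\mathcal Rf$ are uniformly Lipschitz in $x$. They are also equicontinuous in $t$, because translation is continuous in $L^1$.

Put $\beta_\varepsilon(v)=\min(1,v_+/\varepsilon)$. Since $LI^\alpha g$ is bounded, Schauder's theorem gives a continuous solution of
$$w^\varepsilon=I^\alpha g+\mathcal R\big(e_01_{\{t>0\}}-LI^\alpha g-\beta_\varepsilon(w^\varepsilon)\big).$$
As $\beta_\varepsilon$ is nondecreasing, Lemma 2.1 applies, for each $h>0$, to
$$w^\varepsilon(t-h)-w^\varepsilon(t)\qquad\text{and to}\qquad w^\varepsilon(t)-w^\varepsilon(t-h)-\Lambda(t)+\Lambda(t-h).$$
Hence $0\le w^\varepsilon_t\le\Lambda'$. Along a subsequence, $w^\varepsilon\to w$ uniformly and $\beta_\varepsilon(w^\varepsilon)\to\chi$ weakly-$*$, with $\chi=1$ on $\{w>0\}$.

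Set $u=\partial^\alpha w$. By (2.1), $0\le u\le M$, $I^\alpha u=w$, and $u>0$ exactly where $w>0$. So $(u,\chi)$ is a weak solution. Finally, $\Delta w$ is bounded, so the slices $w(\cdot,t)$ are bounded in $W^{2,p}_{\rm loc}$ for all $p<\infty$. Since $w$ is continuous, so is $\nabla w$. ∎

### 2.3. Time slices

From now until §7 we work in compact subsets of $O$ and in time intervals bounded above. Constants may depend on these and on the solution.

Almost everywhere on $\{w=0\}$ we have $u=\Delta w=0$. By (1.2), therefore,
$$Lw=-\chi=-1_{\{w>0\}}\quad\text{in }O\times\mathbb R. \tag{2.3}$$
Since $\Delta w\ge1$ in $\{w>0\}$, the usual comparison with $|y-x|^2/2n$ gives
$$\max_{\overline B_r(x)}w(\cdot,t)\ge\frac{r^2}{2n}\qquad\text{if }x\in\overline{\{w(\cdot,t)>0\}}\text{ and }\overline B_r(x)\subset O. \tag{2.4}$$
As $w\le\Lambda$, it follows that $w$ vanishes on each compact subset of $O$ for a positive time. Hence $w$ is Lipschitz in $(x,t)$ there.

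Since $\int_0^\infty\min(h,d)h^{-1-\alpha}dh=Cd^{1-\alpha}$, the function $u=\partial^\alpha w$ is locally $C^{1-\alpha}$. The function $1_{\{w>0\}}$ is left-continuous in time, so for every $t$
$$\Delta w(\cdot,t)=\big(1+u(\cdot,t)\big)1_{\{w(\cdot,t)>0\}}\quad\text{in }O. \tag{2.5}$$

We use two facts about the obstacle problem with Hölder right-hand side [C1, C2, B, M2, FGS]. Let $v\ge0$ solve $\Delta v=(1+f)1_{\{v>0\}}$, where $f\ge0$ is Hölder continuous and vanishes on $\{v=0\}$. Let $x_0\in\partial\{v>0\}$ and $v_r(x)=r^{-2}v(x_0+rx)$.

**(O1)** As $r\to0$, $v_r$ converges in $C^1_{\rm loc}$ either to $\frac12(x\cdot\nu)_+^2$ with $|\nu|=1$, or to a homogeneous quadratic polynomial $p\ge0$ with $\Delta p=1$. The point $x_0$ is called *regular* in the first case and *singular* in the second.

**(O2)** There are $\eta_0,r_0,\beta_0>0$, depending only on $n$, local bounds for $v$, and the Hölder exponent and norm of $f$, with the following property. Suppose $r\le r_0$ and $|v_r-\frac12(x\cdot\nu)^2_+|\le\eta_0$ in $B_1$. Then all free boundary points in $B_{r/2}(x_0)$ are regular, and in that ball $\{v>0\}$ is the region above a graph in the direction $\nu$. The graph has slope at most $1$, and its $C^{1,\beta_0}$ norm is bounded in terms of $r$ and the same quantities.

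## 3. The time derivative dominates its past

Define
$$m(x,t)=\sup_{t''<t'\le t}\frac{w(x,t')-w(x,t'')}{t'-t''}.$$
This function is locally bounded and vanishes on $\{w=0\}$.

**Lemma 3.1.** For each $t$, $m(\cdot,t)$ is a supremum of nonnegative continuous subharmonic functions in $O$.

*Proof.* Let $V_h(x,t')=(w(x,t')-w(x,t'-h))/h$ and $m_h(x)=\max_{t'\le t}V_h(x,t')$. Then $m(\cdot,t)=\sup_hm_h$, and $LV_h\le0$ by (2.3). Let $H$ be harmonic in a ball and equal to $m_h$ on its boundary. Lemma 2.1, applied to $V_h-H$, gives $m_h\le H$ in the ball. ∎

**Proposition 3.2.** For $D\Subset O$ and $T>0$ there is $c>0$ such that
$$w(x,t+h)-w(x,t)\ge c\,h\,\big(m(x,t)+|\nabla w(x,t)|\big)\qquad(x\in D,\ t\le T,\ 0<h\le1). \tag{3.1}$$

*Proof.* Take concentric balls $B_\rho\subset B_{4\rho}\Subset O$, and put $v=(w(x,t+h)-w(x,t))/h\ge0$. By (2.3), $Lv=0$ in $\{w>0\}$. All constants below are independent of $h$.

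*Step 1: for each $\delta>0$, we have $v\ge c(\delta)>0$ on $\{w\ge\delta\}\cap(B_{3\rho}\times(-\infty,T])$.*

Let $(x_1,t_1)$ lie in this set. There is $\sigma=\sigma(\delta)>0$ such that $w\ge\delta/2$ on $B_\sigma(x_1)\times[t_1-\sigma,\infty)$. Write $v=v_1+v_2$, where $v_1=\vartheta(t)v$ and the continuous cutoff $0\le\vartheta\le1$ equals $1$ for $t\le t_1-\sigma$ and $0$ for $t\ge t_1-\sigma/2$.

For $x\in B_\sigma(x_1)$ we have $\int v_1\,dt\ge w(x,t_1-\sigma)\ge\delta/2$, and $v_1=0$ for $t\le-1$. Hence in $B_\sigma(x_1)\times(t_1-\sigma/2,t_1)$,
$$Lv_2=-Lv_1=c_\alpha\int_{-\infty}^t\frac{v_1(x,t')}{(t-t')^{1+\alpha}}\,dt'\ge c\delta .$$
Let $\phi$ be a smooth bump supported in $B_\sigma(x_1)\times(t_1-\sigma/2,\infty)$, with $\phi(x_1,t_1)=1$ and $|L\phi|\le C(\sigma)$. For small $c(\delta)$, Lemma 2.1 applies to $c(\delta)\phi-v_2$ and proves the claim.

*Step 2: if $V$ is continuous, $|V|\le1$, $V=0$ on $\{w=0\}$, and $LV\le0$ in $\{w>0\}$, all in $B_{4\rho}\times(-\infty,T]$, then $V\le Av$ in $B_\rho\times(-\infty,T]$. The constant $A$ does not depend on $V$.*

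Let $E_\delta=\{0<w<\delta\}\cap(B_{3\rho}\times(0,T))$. As $\delta\to0$ we have $|E_\delta|\to0$. Since $K$ is integrable, we can fix $\delta\le1$ so that the continuous function $U=4n\rho^{-2}K*1_{E_\delta}$ satisfies $0\le U\le\rho^2/2n$ for $t\le T$.

By Step 1 we can choose $A$ so that $Z=V+w-Av$ is nonpositive wherever $x\in B_{3\rho}$ and $w\ge\delta$. Then, for $x\in B_{3\rho}$ and $t<T$,
$$Z\le2,\qquad\{Z>0\}\subset E_\delta,\qquad LZ\le-1\ \text{ in }\{w>0\}.$$

For $y\in B_{2\rho}$, apply Lemma 2.1 in $B_\rho(y)$ to $Z-2\rho^{-2}|x-y|^2-U$. This gives $Z\le\rho^2/2n$ in $B_{2\rho}$. Next, for $y\in B_\rho$, apply it in $B_\rho(y)$ to $Z-|x-y|^2/2n$. This gives $Z(y,t)\le0$, which proves Step 2.

Finally, apply Step 2 to fixed small multiples of $\pm\partial_iw$ and of the translates $V_k(x,t-a)$, $k>0$, $a\ge0$, of the quotients in Lemma 3.1. Taking suprema gives (3.1). ∎

**Proof of Theorem 1(a).** Put $\tau(x)=\inf\{t:w(x,t)>0\}$, so that $\{w>0\}=\{t>\tau\}$. By (3.1), $w_t\ge c|\nabla w|$ a.e. Hence locally
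$$w(y,t+|x-y|/c)\ge w(x,t).$$
This shows that $\tau$ is locally Lipschitz on $O_*$ and that $\Gamma_t\subset\{\tau=t\}$. Conversely, if $\tau(x)=t$, apply (2.4) at times decreasing to $t$ to get $x\in\Gamma_t$. The other assertions were proved in §2. ∎

We define $\Sigma$ as the set of $x\in O_*$ that are singular points of $w(\cdot,\tau(x))$.

## 4. Regular points

### 4.1. Charts

Write $x=(x',x_n)$ and $z=(x',t)\in\mathbb R^n$. The *adapted coordinates* at a regular point $y$ are obtained by translating $(y,\tau(y))$ to the origin and rotating space so that $\nu=e_n$.

**Lemma 4.1.** Each regular point has a neighbourhood $U$ consisting of regular points, with the following property. In adapted coordinates at any $y\in U$, we have $\{w>0\}=\{x_n>\gamma(z)\}$ near the origin, where
$$\gamma(0)=0,\qquad|\nabla_z\gamma|\le C,\qquad\partial_t\gamma\le-c,\qquad|\nabla_{x'}\gamma(z)|\le C|z|^\beta. \tag{4.1}$$
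The size of the neighbourhood, the constants, and $\beta\in(0,\frac12]$ are independent of $y$.

*Proof.* Use adapted coordinates at the given point. By (O1), (2.4) and the continuity of $w$, the hypothesis of (O2) holds for all small $|t|$ at a point of $\Gamma_t$ near $0$, with fixed $r$ and $\nu=e_n$. This gives graphs $\gamma(\cdot,t)$ that are bounded in $C^{1,\beta_0}$ and nonincreasing in $t$. Since $\tau(x',\gamma(x',t))=t$ and $\tau$ is Lipschitz, $\gamma$ decreases in $t$ at a rate at least $c$.

By Lemma 3.1 and the boundary gradient estimate for harmonic functions in $C^{1,\beta_0}$ domains, $m(x,t)\le C\operatorname{dist}(x,\Gamma_t)$ near the origin. Let $d=\gamma(x',t-h)-\gamma(x',t)$. Between the two graphs, and within distance $d$ of $\Gamma_t$, there is a ball of radius $cd$. On it, $w(\cdot,t)\le h\,m(\cdot,t)\le Chd$. Now (2.4) gives $d\le Ch$.

Thus $\gamma$ is Lipschitz in $z$. By interpolation, $\nabla_{x'}\gamma$ is Hölder continuous in $z$. Adapted coordinates at nearby points differ from these by a translation and a small rotation, and (4.1) follows. ∎

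In particular, $\Sigma$ is closed in $O_*$.

### 4.2. An integral equation

Write $\varphi_s=\Phi^1_s$ and $\eta=(\eta',\eta_t)$. Define probability measures $\pi_s$ and a measure $J$ on $\mathbb R^{n-1}\times(0,\infty)$ by
$$\pi_s(d\eta)=\Phi_s^{n-1}(\eta')\,\omega_s(\eta_t)\,d\eta,\qquad J=\int_0^\infty s^{-3/2}\pi_s\,ds .$$
The Laplace transform of $\omega_s$ gives
$$\pi_s\{\eta_t\le1\}\le e^{1-s},\qquad\int\min(1,\eta_t/R)\,d\pi_s\le2\min(1,sR^{-\alpha}).$$
Together with Gaussian moments, this yields, for $\delta,R\in(0,1]$,
$$\int_{|\eta|\le1}|\eta|^{1+\delta}\,dJ\le C_\delta,\qquad\int_{|\eta|\le3R}\eta_t\,dJ\le CR^{1-\alpha/2}\le CR^{1/2}. \tag{4.2}$$
We also use the elementary inequality
$$|\varphi_s(a)-\varphi_s(b)|\le Cs^{-3/2}|a^2-b^2|. \tag{4.3}$$

Work in adapted coordinates at $y\in U$, and regard functions of $(x,t)$ as functions of $(z,a)$ with $a=x_n$. Let $\theta_R(z)=\theta(z/R)$, where $\theta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. For a function $f$ of $z$, set
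$$S_f(z,a)=\int_0^\infty\!\!\int\varphi_s\big(a-f(z-\eta)\big)\,\theta_R(z-\eta)\,\pi_s(d\eta)\,ds,\qquad \mathcal N_f(z)=S_f(z,f(z)).$$
Then $S_\gamma$ is continuous. It is the convolution of $K$ with $\theta_R(z)\,\delta(x_n-\gamma(z))$.

We claim that for small $R$, on $\{|z|+|a|\le cR\}$,
$$\partial_nw=F_R-S_\gamma,\qquad|\partial^jF_R|\le C_jR^{-N(j+1)}. \tag{4.4}$$
Let $\zeta(x)$ be a fixed cutoff, equal to $1$ near $0$, such that the graph of $\tau$ over its support lies in the chart. By (2.3),
$$\zeta w=-K*\big(\zeta\chi+2\nabla\zeta\cdot\nabla w+w\Delta\zeta\big). \tag{4.5}$$
Differentiate in $x_n$, using $\partial_n\chi=\delta(x_n-\gamma(z))$. By (2.2), the terms containing derivatives of $\zeta$ are smooth near $x=0$. Apart from $-S_\gamma$, what remains is the potential of a bounded density on the part of the graph where $|z|\ge R$. On that part, $|(x',\gamma(z))|\ge c|z|\ge cR$, because $\partial_t\gamma\le-c$. So (2.2) gives (4.4).

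Since $\partial_nw=0$ on the interface,
$$F_R(z,\gamma(z))=\mathcal N_\gamma(z). \tag{4.6}$$

This equation is nondegenerate. For $a>0$, (4.1)–(4.3) give
$$|S_\gamma(0,a)-S_\gamma(0,-a)|\le Ca\int_{|\eta|\le2R}\big(|\eta'|^{1+\beta}+\eta_t\big)\,dJ\le CaR^{\beta/2}.$$
By (O1), $\partial_nw(0,a)-\partial_nw(0,-a)=a+o(a)$. Therefore
$$c_R:=\partial_aF_R(0,0)=\tfrac12+O(R^{\beta/2}). \tag{4.7}$$

### 4.3. The bootstrap

**Proposition 4.2.** The graph of $\tau$ over $U$ is $C^\infty$.

*Proof.* Put $\delta=\beta/(12N)$. Suppose the graph is locally $C^\sigma$, where either $\sigma>1$ is not an integer, or $\sigma=1$ and we mean Lipschitz. We show that it is locally $C^{\sigma'}$ for every noninteger $\sigma'\in(\sigma,\sigma+\delta)$. As $\delta$ is fixed, this suffices. All estimates are uniform for $y$ in compact subsets of $U$.

For small $\varepsilon$ let $R=\varepsilon^{1/(6N)}$, and let $\gamma_\varepsilon$ be a mollification of $\gamma$ at scale $\varepsilon$. Use a nonnegative mollifier if $\sigma=1$. Otherwise use one whose moments of orders $1,\dots,\lfloor\sigma\rfloor$ vanish. On $B_{3R}$,
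$$|\gamma-\gamma_\varepsilon|+\varepsilon|\nabla(\gamma-\gamma_\varepsilon)|\le C\varepsilon^\sigma,\qquad|\partial^j\gamma_\varepsilon|\le C_j\varepsilon^{1-j}\ \ (j\ge1),$$
$$\partial_t\gamma_\varepsilon\le-c/2,\qquad|\nabla_{x'}\gamma_\varepsilon|\le CR^\beta .$$
Let $|z|\le\varepsilon$ and $z-\eta\in B_{2R}$. Write
$$a=\gamma(z)-\gamma(z-\eta),\qquad b=\gamma_\varepsilon(z)-\gamma_\varepsilon(z-\eta).$$

*(i) The two integrals are close.* We have
$$|a-b|\le C\varepsilon^{\sigma-1}\min(\varepsilon,|\eta|)\le C\varepsilon^{\sigma-\delta}|\eta|^\delta,\qquad|a+b|\le C(R^\beta|\eta'|+\eta_t).$$
By (4.2) and (4.3),
$$|\mathcal N_\gamma(z)-\mathcal N_{\gamma_\varepsilon}(z)|\le C\varepsilon^{\sigma-\delta}R^\beta=C\varepsilon^{\sigma+\delta}.$$

*(ii) The mollified integral is smooth at scale $\varepsilon$.* We have $|\partial_z^jb|\le C_j\varepsilon^{-j}|\eta|$. Since $\partial_t\gamma_\varepsilon\le-c/2$, we also have $|\eta|\le C(|\eta'|+|b|)$. The chain rule and the bound $|\varphi_s^{(i)}(b)|\le C_is^{-(1+i)/2}e^{-b^2/8s}$ now give
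$$|\partial_z^j\varphi_s(b)|\le C_j\,\varepsilon^{-j}s^{-1/2}\big(1+|\eta'|/\sqrt s\big)^j .$$
The right side is integrable against $1_{\{\eta_t\le1\}}\pi_s(d\eta)\,ds$. Each derivative of $\theta_R$ costs a factor $R^{-1}\le\varepsilon^{-1}$. Hence $|\partial^j\mathcal N_{\gamma_\varepsilon}|\le C_j\varepsilon^{-j}$ on $B_\varepsilon$.

*(iii) The smooth part.* On $B_\varepsilon$ we have $|\gamma|+|\gamma_\varepsilon|\le C\varepsilon$. Since $\varepsilon R^{-3N}=\varepsilon^{1/2}$, (4.4) gives
$$F_R(z,\gamma)-F_R(z,\gamma_\varepsilon)=c_R(\gamma-\gamma_\varepsilon)+O(\varepsilon^{\sigma+1/2}).$$
It also gives $|\partial_z^j[F_R(z,\gamma_\varepsilon(z))]|\le C_j\varepsilon^{-j}$ for $j\ge1$.

Now set
$$G_\varepsilon=\gamma_\varepsilon+c_R^{-1}\big(\mathcal N_{\gamma_\varepsilon}-F_R(\cdot,\gamma_\varepsilon)\big).$$
By (4.6), (4.7) and (i)–(iii), on $B_\varepsilon$,
$$|\gamma-G_\varepsilon|\le C\varepsilon^{\sigma+\delta},\qquad|\partial^jG_\varepsilon|\le C_j\varepsilon^{-j}\quad(j\ge1).$$

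Define $r$ by $r^{\sigma'}=\varepsilon^{\sigma+\delta}$. Then $r/\varepsilon$ is a positive power of $\varepsilon$. So a Taylor polynomial $Q_r$ of $G_\varepsilon$, of sufficiently high fixed degree, satisfies $|\gamma-Q_r|\le Cr^{\sigma'}$ on $B_r$.

The coefficients of order $j$ of $Q_r-Q_{2r}$ are therefore $O(r^{\sigma'-j})$. Summing over dyadic $r$, we see that the coefficients of $Q_r$ of order $j<\sigma'$ converge at rate $r^{\sigma'-j}$, while those of order $j>\sigma'$ are $O(r^{\sigma'-j})$. Thus a single polynomial $Q$ of degree $\lfloor\sigma'\rfloor$, with bounded coefficients, satisfies
$$|\gamma(z)-Q(z)|\le C|z|^{\sigma'}.$$

This holds uniformly at every base point. Apply the implicit function theorem to the rotated graphs of these polynomials. We obtain expansions of the same order, with uniform constants, at every point of one fixed chart. This is Campanato's characterization of $C^{\sigma'}$. ∎

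Since $-C\le\partial_t\gamma\le-c$, the function $\tau$ is smooth and $\nabla\tau\ne0$ on $O_*\setminus\Sigma$.

### 4.4. The equations hold classically

Let $x_0\in O_*\setminus\Sigma$ and $t_0>\tau(x_0)$. Use (4.5) with $\zeta$ supported very near $x_0$. Up to a smooth function, near $(x_0,t_0)$,
$$w(x,t)=-\int\zeta(x-y)\int_0^{t-\tau(x-y)}K(y,h)\,dh\,dy .$$
The upper limit stays in a compact interval $H\subset(0,\infty)$. By the bounds on $\omega_1$,
$$\int\sup_{h\in H}|\partial_h^jK(y,h)|\,dy\le\int_0^\infty\sup_{h\in H}|\omega_s^{(j)}(h)|\,ds<\infty .$$
So $w$ and $u=\Delta w-1$ are smooth near $(x_0,t_0)$.

For the Stefan condition, use adapted coordinates at $x_0$ and fix a small $R$. Put $\varrho=-\theta_R\,\partial_t\gamma$, so that $\varrho(0)=1/|\nabla\tau(x_0)|$. Differentiating (4.5) in $t$ shows that, up to a smooth function of $a$,
$$w_t(0,a)=-\int_0^\infty\!\!\int\varphi_s\big(a-\gamma(-\eta)\big)\,\varrho(-\eta)\,\pi_s(d\eta)\,ds .$$
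Replace the double integral by $\varrho(0)\int_0^1\varphi_s(a)\,ds$. The $a$-derivative of the integrand of the error is bounded by
$$Cs^{-3/2}|\gamma(-\eta)|1_{\{|\eta|\le2R\}}+Cs^{-1}\min(1,|\eta|)\quad\text{for }s\le1,$$
and by $C1_{\{\eta_t\le1\}}$ for $s\ge1$. These bounds are integrable, so the error is $C^1$ in $a$.

The function $\int_0^1\varphi_s(a)\,ds+|a|/2$ is also $C^1$. Hence $w_t(0,a)-\varrho(0)|a|/2$ is $C^1$. Since $w_t(0,a)=0$ for $a<0$, we get $\partial_aw_t(0,0+)=\varrho(0)$, which is the Stefan condition.

This proves Theorem 1(b), apart from the rectifiability of $\Sigma$, which is proved in §6.

## 5. Melting near singular points

### 5.1. A cubic lower bound

The next lemma is purely elliptic. Its constant must be independent of $A$ and $r$, because we will let $A$ depend on $r$.

**Lemma 5.1.** Let $n\ge2$, $\kappa\in(0,1)$ and $\mathcal C=\{(n-1)x_n^2\le|x'|^2\}$. Let $0\le v\in C^1(\overline B_{r_0})$ solve $\Delta v=1_{\{v>0\}}+f$, and put $q=v-x_n^2/2$. Suppose that
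$$\{v=0\}\subset\mathcal C,\qquad |q|+|x||\nabla q|=o(|x|^2)\ \text{ as }x\to0 .$$
If $A\ge1$, $0<r\le r_0/20$, and $|f(x)|\le A|x|^\kappa(|x|+r)$ in $B_{r_0}$, then
$$q\ge-CAr^3\quad\text{in }B_{4r},$$
where $C$ depends only on $n,\kappa,r_0$ and $\|q\|_{C^1}$.

*Proof.* Let $0\le\zeta\in C_c^\infty(B_{r_0})$ equal $1$ on $B_{r_0/2}$, and put $\tilde q=\zeta q$. Then $\tilde q\ge0$ on $\Pi=\{y_n=0\}$, and
$$\Delta\tilde q=\tilde f-\zeta1_{\{v=0\}},\qquad|\tilde f(y)|\le CA|y|^\kappa(|y|+r)1_{B_{r_0}}.$$
Define the positive measure
$$d\lambda=|y_n|\,\zeta1_{\{v=0\}}\,dy+\tilde q\,d\mathcal H^{n-1}|_\Pi .$$

*Step 1: a bound for $\lambda$.* The harmonic function $P(y)=y_n|y|^{-n}$ satisfies
$$\partial_nP=\frac{|y'|^2-(n-1)y_n^2}{|y|^{n+2}},\qquad\partial_n^2P=-\frac{ny_n\big(3|y'|^2-(n-1)y_n^2\big)}{|y|^{n+4}} .$$
For $0<\rho\le r_0$ and $y_n\ge0$, define
$$\psi(y)=P(y)+\rho\,\partial_nP(y)-P(y+\rho e_n)=-\int_0^\rho(\rho-s)\,\partial_n^2P(y+se_n)\,ds,$$
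and extend $\psi$ evenly across $\Pi$. It is harmonic off $\Pi$, and
$$|\psi|+|y||\nabla\psi|\le C\rho|y|^{-n}\min(1,\rho/|y|).$$

The function $\psi$ has two sign properties. First, $P(y',\cdot)$ is concave and increasing on $[0,|y'|/\sqrt{n-1}]$, and decreasing afterwards. Its tangent line at a point of that interval therefore lies above its graph to the right of that point. So $\psi\ge0$ on $\mathcal C$. The integral formula gives, in addition,
$$\psi\ge c\rho^2|y_n||y|^{-n-2}\quad\text{on }\mathcal C\cap\{|y|\ge C_0\rho\}$$
for some $C_0=C_0(n)\ge1$. Second,
$$\partial_n\psi(y',0+)=|y'|^{-n}-(|y'|^2+\rho^2)^{-n/2}+n\rho^2(|y'|^2+\rho^2)^{-n/2-1}$$
is positive, and it is at least $c\rho^2|y'|^{-n-2}$ for $|y'|\ge\rho$.

Apply Green's formula in both half-spaces, with a small ball around $0$ removed. The terms on the small sphere tend to zero because $|q|+|y||\nabla q|=o(|y|^2)$. The terms $\psi\,\partial_n\tilde q$ on $\Pi$ cancel. We obtain
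$$\int_{\{v=0\}}\zeta\psi+2\int_\Pi\tilde q\,\partial_n\psi(y',0+)=\int\psi\tilde f\le CA(\rho^2+r\rho^{1+\kappa}).$$
Both integrands on the left are nonnegative. After renaming $C_0\rho$ as $\rho$, we get
$$\int_{|y|\ge\rho}|y|^{-n-2}\,d\lambda\le CA(1+r\rho^{\kappa-1}).$$
Summing over dyadic annuli gives $\int_{|y|\le r}|y|^{-n-1}d\lambda\le CAr$. Consequently
$$\int k\,d\lambda\le CAr^3,\qquad\text{where }k(y)=r^2|y|^{-n-1}\min(1,r/|y|). \tag{5.1}$$

*Step 2: a representation of $q$.* By symmetry it suffices to treat $x\in B_{4r}$ with $x_n>0$. Let $G(x,y)\ge0$ be the Dirichlet Green function of $\{y_n>0\}$. Let $T(x,y)$ be its Taylor polynomial of degree two in $x$ at $x=0$, and put $\Psi(y)=G(x,y)-T(x,y)$. Then $-\Delta\Psi=\delta_x$ in the half-space, and $\Psi=0$ on $\Pi\setminus\{0\}$.

The function $G$ is the difference of two Newtonian kernels with poles at $y$ and at its reflection, which are $2y_n$ apart. Hence
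$$|T|\le Cy_nk(y)\ \text{ for }|y|\le8r,\qquad|\Psi|\le Cy_nk(y)\ \text{ for }|y|\ge8r .$$
Since $G\ge0$, we get $\Psi\ge-Cy_nk$ in the whole half-space. It follows that $\partial_n\Psi\ge-Ck$ on $\Pi$. The same bounds, together with $\int_{B_{8r}\cap\{y_n>0\}}G\,dy\le Cr^2$, give $\int|\Psi\tilde f|\le CAr^3$.

In Green's formula the origin again contributes nothing. By (5.1),
$$q(x)=\int_\Pi\tilde q\,\partial_n\Psi+\int_{\{v=0,\ y_n>0\}}\zeta\Psi-\int_{\{y_n>0\}}\Psi\tilde f\ \ge\ -C\int k\,d\lambda-CAr^3\ \ge\ -CAr^3. \qquad∎$$

### 5.2. The time needed to melt a ball

Fix a point of $\Sigma$ and take it as the spatial origin. Let $t_0=\tau(0)$, and let $p$ be the blow-up in (O1). In the rest of this section, constants may depend on the point but not on the small radius $r$. Define
$$\mu(r)=\sup_{|x|\le r}m(x,t_0),\qquad\Theta(r)=\sup_{B_r}\tau-t_0,$$
$$E(r)=\sup_{B_{4r}}\big(p-w(\cdot,t_0)\big)_++r^2\sup_{B_{4r}}u(\cdot,t_0).$$

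The Lipschitz bound for $\tau$ gives $w(x,t_0)\le C|x|\,m(x,t_0)$. Combining this with (2.4) gives the first estimate below. The second follows from (2.1), since $w_t(x,t)=0$ for $t<t_0-C|x|$:
$$\mu(r)\ge cr,\qquad u(x,t_0)\le C|x|^{1-\alpha}\mu(|x|). \tag{5.2}$$

**Lemma 5.2.** For small $r$, $\ \Theta(r)\le C\big(r^{2/\alpha}+E(r)/\mu(r)\big)$.

*Proof.* Let $x_1\in B_r$ with $h=\tau(x_1)-t_0>0$. For small $r$ we have $h\le1$. Abbreviate $E=E(r)$ and $\mu=\mu(r)$, and put
$$Y(x,t)=w(x,\max(t,t_0))-p(x).$$
For $t>t_0$, (2.1) and $w_t\ge0$ give
$$u(x,t)-\partial^\alpha Y(x,t)=\frac1{\Gamma(1-\alpha)}\int_{-\infty}^{t_0}(t-t')^{-\alpha}w_t\,dt'\le u(x,t_0).$$
Using (2.5), $\Delta p=1$ and (3.1), we find that in $B_{4r}\times(-\infty,t_0+h]$
$$LY\ge-E/r^2,\qquad Y\ge-E+c\,(t-t_0)_+\,m(x,t_0).$$

Let $\overline Y$ be the spherical average of $Y$ about $x_1$. It also satisfies $L\overline Y\ge-E/r^2$ and $\overline Y\ge-E$. Since $\overline B_r\subset B_{2r}(x_1)$, Lemma 3.1 and the Poisson formula show that the average of $m(\cdot,t_0)$ over $\partial B_{3r}(x_1)$ is at least $c\mu$. So on this sphere,
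$$\overline Y\ge-E+c_1\mu\,(t-t_0)_+ .$$

Consider the barrier
$$W=-E+c_1\mu\,(t-t_0)_+-\Big(\frac E{r^2}+\frac{c_1\mu\,h^{1-\alpha}}{\Gamma(2-\alpha)}\Big)\frac{9r^2-|x-x_1|^2}{2n}.$$
It satisfies $LW\le-E/r^2$ for $t\le t_0+h$. It lies below $\overline Y$ on the sphere and for $t\le t_0$. Lemma 2.1 gives
$$W(x_1,t_0+h)\le Y(x_1,t_0+h)=-p(x_1)\le0 .$$
Thus $\mu h\le CE+C\mu h^{1-\alpha}r^2$, which implies the claim. ∎

Let $\Sigma^k$, $0\le k\le n-1$, be the set of singular points at which $\dim\{p=0\}=k$. Put $\kappa=(1-\alpha)/2$.

**Proposition 5.3.** At every singular point, $\Theta(r)=o(r)$. If $n\ge2$, then at every point of $\Sigma^{n-1}$ at least one of the following holds:

- **(A)** $\Theta(r)\le Cr^2$ for all small $r$;
- **(B)** $\Theta(r_j)\le Cr_j^{2+\kappa}$ along a sequence $r_j\to0$.

*Proof.* By (O1) and (5.2), $E(r)=o(r^2)$ and $\mu(r)\ge cr$. Lemma 5.2 gives the first assertion.

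At a point of $\Sigma^{n-1}$, rotate so that $p=x_n^2/2$. By (O1), for small $r_0$ the zero set of $w(\cdot,t_0)$ in $\overline B_{r_0}$ lies in $\mathcal C$. Define
$$A(r)=1+\sup_{r\le\rho\le r_0}\rho^{\kappa-1}\mu(\rho).$$
By (5.2), for $|x|\le r_0$,
$$u(x,t_0)\le CA(r)\,|x|^{2\kappa}(|x|+r)^{1-\kappa}\le CA(r)\,|x|^\kappa(|x|+r).$$
Lemma 5.1 therefore gives $E(r)\le CA(r)r^3$. Since $2/\alpha\ge2+\kappa$, Lemma 5.2 yields
$$\Theta(r)\le Cr^{2+\kappa}+C\,\frac{A(r)\,r^3}{\mu(r)} .$$

If $A$ is bounded, then (A) follows from $\mu(r)\ge cr$.

Otherwise, choose $r_j\in[1/j,r_0]$ nearly attaining the supremum in $A(1/j)$. Since $\mu$ is bounded, $r_j\to0$. For large $j$ we have $A(r_j)\le A(1/j)\le2r_j^{\kappa-1}\mu(r_j)$, and (B) follows. ∎

## 6. The size of the singular set

### Rectifiability

Let $x\in\Sigma^k$. If $\tau(y)\ge\tau(x)$, then $w(y,\tau(x))=0$, and (O1) gives
$$\operatorname{dist}(y-x,\{p=0\})=o(|y-x|).$$
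We can therefore choose a $k$-plane $V$ from a fixed countable dense family, and an integer $j$, such that
$$\operatorname{dist}(y-x,V)\le\tfrac12|y-x|\qquad\text{whenever }|y-x|<1/j\text{ and }\tau(y)\ge\tau(x).$$

Group the points of $\Sigma^k$ according to $(V,j)$. Divide each group into countably many *pieces* of diameter less than $1/j$, each compactly contained in $O_*$. For any two points of a piece, the inequality applies at the one with the smaller melting time. So the projection onto $V$ is bi-Lipschitz on the piece, and the piece lies in a $k$-dimensional Lipschitz graph.

This completes the proof of Theorem 1(b). It also shows that $\Sigma^0$ is countable.

### Proof of Theorem 1(c)

Suppose $S\Subset O_*$ lies in a $k$-dimensional Lipschitz graph. At most $C\ell^{-k}$ dyadic cubes $Q$ of side $\ell\le1$ meet $S$. For these cubes, put $M_Q=\sup_{Q\cap S}\tau$.

**The case $n\le2$.** The set $\Sigma^0$ contributes countably many times, which settles $n=1$.

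For $n=2$, let $S$ be a piece of $\Sigma^1$ and let $1<\theta<2$. By Proposition 5.3, every $x\in S$ satisfies $\tau(x)\in[M_Q-\ell^\theta,M_Q]$ for infinitely many dyadic cubes $Q\ni x$. Since $\sum_\ell\ell^{-1}\ell^{\theta d}<\infty$ for $d>1/\theta$, we get $\dim_{\mathcal H}\tau(S)\le1/\theta$. Now let $\theta\uparrow2$.

**The case $n\ge3$.** Put $d=n-3$. Call $S$ *negligible* if $\mathcal H^d(S\cap\Gamma_t)=0$ for a.e. $t$. For $n=3$ this says that $S\cap\Gamma_t$ is empty for a.e. $t$. We show that $\Sigma$ is covered by countably many negligible sets. The functions
$$f_{\ell,h}(t)=\ell^d\,\#\{Q\text{ of side }\ell\text{ meeting }S:\ M_Q-h\le t\le M_Q\}$$
satisfy $\int f_{\ell,h}\,dt\le C\ell^{d-k}h$.

*Step 1.* Let $k>d$, and suppose that at each $x\in S$
$$\tau(y)\le\tau(x)+o(|y-x|^{k-d})\qquad(S\ni y\to x).$$
We claim that $S$ is negligible.

Given $\eta>0$, let $S_j$ be the set of $x\in S$ such that $\tau(x)\ge M_Q-\eta\ell^{k-d}$ for all dyadic $Q\ni x$ of side $\ell\le2^{-j}$. Then
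$$\mathcal H^d(S_j\cap\Gamma_t)\le C\liminf_{\ell\to0}f_{\ell,\eta\ell^{k-d}}(t).$$
Since $S_j\uparrow S$, the same bound holds for $S$. By Fatou's lemma, the right side has integral at most $C\eta$. Letting $\eta\to0$ proves the claim.

Take $k=n-2$. By the first assertion of Proposition 5.3, all pieces of $\Sigma^0,\dots,\Sigma^{n-2}$ are negligible.

*Step 2.* Let $S$ consist of the points of a piece of $\Sigma^{n-1}$ at which (B) holds. The sum $\sum_\ell f_{\ell,\ell^{2+\kappa/2}}$ has integral at most $C\sum_\ell\ell^{\kappa/2}<\infty$, so it is finite for a.e. $t$. By (B), each point of $S\cap\Gamma_t$ lies in infinitely many of the cubes counted by this sum at $t$. Hence $S$ is negligible.

*Step 3.* The points of a piece at which (A) holds split into countably many sets $S$ on which
$$|\tau(x)-\tau(y)|\le C|x-y|^2 .$$
We finish with an argument of Sard type (compare [Ba]). Replace $S$ by its closure, and identify it by the bi-Lipschitz projection with a compact subset of $\mathbb R^{n-1}$.

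Let $x$ be a Lebesgue density point of $S$, and fix an integer $j$. For $y\in S$ close enough to $x$, each point dividing the segment $[x,y]$ into $j$ equal parts lies within $|x-y|/j$ of $S$. Adding the quadratic bounds along the resulting chain gives
$$|\tau(x)-\tau(y)|\le C|x-y|^2/j .$$
Thus $|\tau(x)-\tau(y)|=o(|x-y|^2)$. By Step 1 with $k=n-1$, the density points form a negligible set.

The remaining set $S'$ is $\mathcal H^{n-1}$-null. Given $\eta>0$, cover it by subsets of $S$ of diameters at most $r_i$, with $\sum r_i^{n-1}<\eta$. Their images under $\tau$ lie in intervals $J_i$ of length $Cr_i^2$. The $d$-dimensional Hausdorff content of $S'\cap\Gamma_t$ is at most $C\sum r_i^d1_{J_i}(t)$, and this function has integral at most $C\eta$. So $S'$ is negligible.

Theorem 1 is proved. ∎

## 7. Proof of Corollary 2

**Existence and uniqueness.** Solve the problem on $(0,\ell)$, with boundary temperature $0$ at $\ell$. In Proposition 2.2 we may take $M=\max(g,\|e_0\|_\infty)$, independently of $\ell$.

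By (2.5), $w(\cdot,t)$ is convex on $(b,\ell)$. It is nonnegative and vanishes at $\ell$, so its positivity set there is an interval $(b,s(t))$, possibly empty. Since $w_{xx}\ge1$ on this interval,
$$w(a,t)\ge\tfrac12(s(t)-a)^2\qquad(b\le a\le s(t)). \tag{7.1}$$
Thus $s(t)\le b+\sqrt{2\Lambda(t)}$. Taking $\ell$ large and extending by zero gives a solution on the half-line. Uniqueness follows from Proposition 2.2.

**Smoothness.** We show that $s(t_1)>b$ for every $t_1>0$. This is clear if $b=0$. If $b>0$, then $Lw\ge0$ in $(0,b)\times\mathbb R$. Put $k=2b/t_1$ and
$$v=\varepsilon\big(e^{\lambda(k(t-t_1/2)-x)}-1\big).$$
We have $Lv\le0$ once $\lambda^2\ge(k\lambda)^\alpha$. For small $\varepsilon$, Lemma 2.1 gives $v\le w$ on $[0,b]\times(-\infty,t_1]$. Since $v(b,t_1)=0$ and $v_x(b,t_1)<0$, we cannot have $w=w_x=0$ at $(b,t_1)$. Hence $s(t_1)>b$.

Every front point is regular, because $w(\cdot,t)$ vanishes to its right. By Theorem 1(b), $s=\tau^{-1}$ is smooth and $s'>0$.

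**Asymptotics.** Let $w_0,s_0$ correspond to $b=0$. That problem is invariant under $w\mapsto\lambda^{-2}w(\lambda x,\lambda^{2/\alpha}t)$. By uniqueness, $s_0(t)=ct^{\alpha/2}$ with $c=c(\alpha,g)>0$.

Let $\phi(x)=\int_0^b\min(x,y)e_0(y)\,dy$. This function is bounded and nonnegative, and $-\phi''=e_0$. Lemma 2.1, applied to $w_0-w$ and to $w-w_0-\phi$, gives
$$w_0\le w\le w_0+\phi .$$
Using (7.1) at $a=\max(b,s_0(t))$, we conclude that
$$s_0(t)\le s(t)\le s_0(t)+\Big(2\int_0^by\,e_0(y)\,dy\Big)^{1/2}\qquad\text{whenever }s_0(t)\ge b. \qquad∎$$
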